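\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmq}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:} }

\begin{document}

\title{The hydrodynamic limit of the XY rotor model\\ in the ordered phase}
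\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a lattice of coupled rotors in dimension $d\geq 3$, whose equilibrium is the nearest-neighbor XY model. The temperature is fixed, anywhere in the ordered phase outside a countable set. The Hamiltonian dynamics is perturbed by rare exchanges of momenta, and possibly by a weak friction. We prove a hydrodynamic limit for the magnetization, starting from an arbitrary $H^1$ profile of directions. Without friction its phase solves the wave equation, and the squared speed is the helicity modulus, as predicted by Halperin and Hohenberg. With friction we obtain the damped wave equation and the harmonic map heat flow. The main step is to identify the spin current, a quantity of order $1/N$, in every state whose relative entropy is of order $N^{d-2}$.
\end{abstract}

\tableofcontents

\section*{Introduction}

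When a continuous symmetry is spontaneously broken, the direction of the order parameter is a slow variable, although it is not conserved. Its macroscopic evolution is the subject of the hydrodynamic theory of spin waves of Halperin and Hohenberg [HH]. For planar spins the theory rests on two laws. The phase of the magnetization turns at the local angular velocity, and the current of angular momentum is the gradient of the phase multiplied by an equilibrium coefficient, the helicity modulus $\Upsilon$ of [FBJ]. Together they give a wave equation, the analogue of second sound in a superfluid. The purpose of this paper is to derive it from a microscopic dynamics, at fixed temperature and for profiles of any amplitude.

The entropy methods of [GPV] and [Y], which were extended to Hamiltonian systems with conservative noise in [OVY] and [BEO], do not see this equation. On a torus of side $N$ they compute currents up to errors $o(1)$. For rotors the current vanishes in every translation invariant equilibrium state (see [S]), and the term we need is of order $1/N$. Funaki and Spohn [FS] treated real-valued fields with a strictly convex interaction, which excludes the cosine. For XY and Heisenberg spins, Gao, Kirkpatrick, Marzuola, Mattingly and Newhall [GKMMN] point out this obstruction to a hydrodynamic limit. They derive the harmonic map heat flow from a Metropolis dynamics by letting the temperature vanish like a power of $N$. Even at equilibrium, the precise descriptions of spin waves in [BO] and [DW] require a very low temperature.

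We shall prove the hydrodynamic limit in dimension $d\geq3$ at all but countably many temperatures below the critical one. The initial law is only required to have a profile and a relative entropy of order $N^{d-2}$, which is the cost of a smooth rotation of the spins. The noise conserves energy and angular momentum, and the number of exchanges per rotor and per unit of macroscopic time may diverge arbitrarily slowly. If a weak friction is added, the same proof yields the damped wave equation and the harmonic map heat flow into the circle. To our knowledge, no hydrodynamic limit at fixed temperature was known for the order parameter of a short-range lattice model with a broken compact continuous symmetry.

The current is identified by a coarse-graining argument. As in [GOVW], the macroscopic coefficient appears in the Hessian of a coarse-grained Hamiltonian. Here that Hamiltonian is not convex, but along slow rotations its Hessian is bounded \emph{above} by $\Upsilon$, in every configuration. We then bound the cost of a profile from \emph{below}, with the same constant. Two parabolas with the same curvature can be ordered only if their linear terms agree, and this determines the current. The lower bound is the delicate part. It requires showing that a magnetic field of order $N^{-2}$ holds the spins as firmly as a boundary condition, which we do by a differential inequality that trades field against temperature.

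Section 1 describes the model, the classical results that we use, and our two theorems. The theorem on the current is proved in Section 2, and it is applied to the dynamics in Section 3.

\section*{Notation}

\begin{itemize}
\item[-] $d\geq 3$ is fixed, $N$ is even, $\T_N=(\Z/N\Z)^d$, $\T^d=\R^d/\Z^d$ and $\Lambda_\ell=\{1,\dots,\ell\}^d$.
\item[-] For an oriented edge $e=(x,y)$, $\nabla_e\theta=\theta_y-\theta_x$ and $\partial e=1_y-1_x$. Each edge is counted once.
\item[-] $|\cdot|$, $|\cdot|_1$ and $|\cdot|_\infty$ are the $\ell^2$, $\ell^1$ and $\ell^\infty$ norms on the lattice. $\|\cdot\|$ is the $L^2$ norm on $\T^d$ or on $[0,T]\times\T^d$. A function $\varphi$ on $\T^d$ is identified with $x\mapsto\varphi(x/N)$.
\item[-] $\Pi_R$ is the projection of $L^2(\T^d)$ on the Fourier modes $|q|\leq R$.
\item[-] $\B$ is the set of $S:\T^d\to\mathbb C$ with $|S|\leq1$. It is compact and metrizable for the weak topology of $L^2$, and we fix a distance on it.
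\item[-] $\Ent(\nu|\mu)$ is the relative entropy. By the entropy inequality we mean $\int X\,d\nu\leq\Ent(\nu|\mu)+\log\int e^Xd\mu$, or its consequence $\nu(E)\log(1/\mu(E))\leq\Ent(\nu|\mu)+\log2$.
\item[-] $C$ and $c$ denote positive constants that do not depend on $N$, and $o(1)$ refers to $N\to\infty$.
\end{itemize}

\section{Background and Main Results}

\subsection{The XY model}

Each site of $\T_N$ carries an angle $\theta_x\in\R/2\pi\Z$. The potential energy and the Gibbs measure are
$$V(\theta)=-\beta\sum_e\cos\nabla_e\theta,\qquad \rho_N(d\theta)\propto e^{-V(\theta)}d\theta .$$
Let $\la\cdot\ra^+$ be the Gibbs state on $\Z^d$ obtained with boundary condition $\theta=0$, and let $m=\la\cos\theta_0\ra^+$. There is $\beta_c<\infty$ such that $m=0$ for $\beta<\beta_c$ and $m>0$ for $\beta>\beta_c$ [FSS]. The pressure is convex in $\beta$, so it is differentiable outside a countable set.

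\begin{thm}[{[FP], see also [MMP]}]\label{FP}
If the pressure is differentiable at $\beta$, then $\la\cdot\ra^+$ is an extremal Gibbs state, and every translation invariant Gibbs state is a mixture of rotations of $\la\cdot\ra^+$.
\end{thm}

We shall also use four classical inequalities.

\begin{thm}\label{classical}
On a finite graph with couplings $J_e\geq0$, consider the weight
$$\exp\Big(\sum_eJ_e\cos\nabla_e\theta+\sum_x\big(h^1_x\cos\theta_x+h_x^2\sin\theta_x\big)\Big).$$

(i) {\rm[Gi]} If $h^1\geq0$ and $h^2=0$, then for every integer vector $n$, $\la\cos n\cdot\theta\ra$ is nonnegative and nondecreasing in $J$ and $h^1$.

(ii) {\rm[D], [KPV]} Let $h^1,h^2\geq0$. Products of factors $\cos\theta_x$ have nonnegative means and nonnegative covariances, and so do products of factors $\sin\theta_x$. A product of cosines and a product of sines have a nonpositive covariance.

(iii) {\rm(Lee--Yang theorem, [LS])} For complex fields set $h_x^\pm=h^1_x\mp ih_x^2$. The partition function does not vanish if $\re h_x^\pm>0$ for all $x$.

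(iv) {\rm(Gaussian domination, [FSS])} If $g:\T_N\to\R^2$ has mean zero, then
$$\int\exp\Big(\sum_xg_x\cdot(\cos\theta_x,\sin\theta_x)\Big)d\rho_N\leq\exp\Big(\frac1{2\beta}\,g\cdot(-\Delta)^{-1}g\Big).$$
\end{thm}

\subsection{The helicity modulus and the spin current}

For a cube $\Lambda$ and a boundary condition $\omega$, let
$$W_\Lambda(\omega)=-\log\int\exp\Big(\beta\sum_{e\cap\Lambda\neq\emptyset}\cos\nabla_e\theta\Big)d\theta_\Lambda,\qquad\theta=\omega\text{ outside }\Lambda .$$
The helicity modulus measures the response to the boundary condition $\omega_x=tx_1$:
$$\Upsilon_\ell=\ell^{-d}\,\frac{d^2}{dt^2}\Big|_{t=0}W_{\Lambda_\ell}(tx_1),\qquad\Upsilon=\lim_{\ell\to\infty}\Upsilon_\ell .$$

\begin{prop}\label{upsilon}
The limit exists, lies in $[0,\beta]$ and is nondecreasing in $\beta$. If $\beta>\beta_c$ and the pressure is differentiable at $\beta$, then $\Upsilon\geq\beta m^2>0$.
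\end{prop}

\begin{defn}
We call $\beta$ regular if $\beta>\beta_c$, the pressure is differentiable at $\beta$, and $\Upsilon$ is left-continuous at $\beta$. A sequence $\nu_N$ of laws of $\theta$ is admissible if $\Ent(\nu_N|\rho_N)\leq C_0N^{d-2}$ for some constant $C_0$.
\end{defn}

All but countably many $\beta>\beta_c$ are regular. The profile of a configuration is the step function $S^N\in\B$ equal to $e^{i\theta_x}$ on the cell $x/N+[0,1/N)^d$. Under admissible measures, its limits will lie in
$$\cM=\{S\in H^1(\T^d;\mathbb C):\ |S|=m\text{ a.e.}\}.$$
For $S\in H^1$ we set $D(S)=m^{-2}\im(\bar S\nabla S)$. An $H^1$ map from a box to the unit circle has a real lifting in $H^1$ [BZ]. Thus $S\in\cM$ is locally of the form $me^{i\vartheta}$, and $D(S)=\nabla\vartheta$.

The spin current, tested against the gradient of $\varphi\in C^\infty(\T^d;\R)$, is
$$J_N(\varphi)=N^{2-d}\sum_e\beta\sin(\nabla_e\theta)\,\nabla_e\varphi .$$
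The trivial bound on this quantity is of order $N$. To coarse-grain it, consider the cubes $\Lambda_\ell+z$, $z\in(\ell+1)\Z^d$, that are contained in $\{1,\dots,N-1\}^d$. Let $\Gamma$ be the complement of their union in $\T_N$, and let $J_{N,\ell}(\varphi)$ be the conditional expectation of $J_N(\varphi)$ given $\theta_\Gamma$ under $\rho_N$.

\begin{thm}[Identification of the current]\label{current}
Let $\beta$ be regular and $\nu_N$ be admissible. For every smooth $\varphi$,
$$\lim_{\ell,R\to\infty}\ \limsup_{N\to\infty}\int\Big|J_{N,\ell}(\varphi)-\Upsilon\int_{\T^d}D(\Pi_RS^N)\cdot\nabla\varphi\Big|\,d\nu_N=0 .$$
\end{thm}

\subsection{Rotor dynamics}

We now give each rotor an angular momentum $p_x\in\R$. The generator is $\mathcal L=\mathcal A+\sigma_N\mathcal S+\gamma_N\mathcal O$, where
$$\mathcal A=\sum_x\big(p_x\partial_{\theta_x}-\partial_{\theta_x}V\,\partial_{p_x}\big),\qquad\mathcal Sf=\sum_e(f^e-f),\qquad\mathcal O=\sum_x\big(\partial^2_{p_x}-p_x\partial_{p_x}\big).$$
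Here $f^e$ is $f$ evaluated after exchanging the two momenta at the ends of $e$. The product $\mu_N$ of $\rho_N$ and of standard Gaussian momenta is invariant. When $\gamma_N=0$, the energy $\frac12|p|^2+V$ and the angular momentum $\sum p_x$ are conserved. We assume that
\begin{equation}\label{rates}
0<\sigma_N\leq1,\qquad\gamma_N\geq0,\qquad\frac{N^{-1}+\gamma_N}{\sigma_N}\longrightarrow0 .
\end{equation}
Time is accelerated by the factor $\tau_N=N+\gamma_NN^2$, and we assume that $N/\tau_N\to a\in[0,1]$. We write $S^N_t$ for the profile at microscopic time $\tau_Nt$, and $P^N_t$ for the step function with values $\tau_Np_x$ at that time.

\begin{thm}[Hydrodynamic limit]\label{hydro}
Let $\beta$ be regular, and assume (\ref{rates}). Suppose that the initial laws have relative entropy at most $C_0N^{d-2}$ with respect to $\mu_N$, and that $S^N_0$ converges in probability in $\B$ to some $S_0=me^{i\vartheta_0}\in\cM$. If $a>0$, suppose also that for some $v_0\in L^2(\T^d)$ and every smooth $\varphi$,
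$$N^{1-d}\sum_x\varphi(x/N)\,p_x(0)\longrightarrow\int v_0\varphi\qquad\text{in probability.}$$
Then, for every $t\geq0$,
$$S^N_t\longrightarrow m\,e^{i\vartheta(t)}\qquad\text{in probability in }\B,$$
where $\vartheta$ is the solution of
\begin{equation}\label{pde}
a^2\,\partial_t^2\vartheta+(1-a)\,\partial_t\vartheta=\Upsilon\Delta\vartheta,\qquad\vartheta(0)=\vartheta_0,
\end{equation}
with $a\,\partial_t\vartheta(0)=v_0$ if $a>0$. Moreover $P^N\to\partial_t\vartheta$ in probability, in the sense of distributions in space and time.
\end{thm}

The phase $\vartheta_0$ may wind around the torus. Equation (\ref{pde}) is understood as an equation for the periodic function $\vartheta-\vartheta_0$, and is solved by Fourier series. The case $\gamma_N\ll1/N$ gives the wave equation with speed $\sqrt\Upsilon$. The case $1/N\ll\gamma_N\ll\sigma_N$ gives $a=0$, and then $u=e^{i\vartheta}$ solves the harmonic map heat flow $\partial_tu=\Upsilon(\Delta u+|\nabla u|^2u)$.

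\begin{rmq}[On the assumptions]
Here is an initial law for smooth $\vartheta_0$ and $v_0$. Condition $\mu_N$ on the event that the argument of $\sum e^{i\theta_x}$ lies in $[-1/N,1/N]$, at an entropy cost $\log(\pi N)$. Then add $\vartheta_0(x/N)$ to $\theta_x$ and $v_0(x/N)/N$ to $p_x$. The first order change of $V$ has mean zero by the symmetry $\theta\to-\theta$, so the entropy is $O(N^{d-2})$. The profile converges by Lemma \ref{profiles} below. The theorem does not require the initial entropy to be the smallest one compatible with the profile.
\end{rmq}

\begin{rmq}
The theorem does not cover the noiseless dynamics, nor a friction comparable to the exchange rate. In particular it does not cover the overdamped dynamics of [GKMMN]. Our use of correlation inequalities restricts us to planar spins.
\end{rmq}

\section{Proof of Theorem \ref{current}}

\subsection{Twisted partition functions}

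Consider a finite graph, possibly with multiple edges, with couplings $J_e\geq0$ and with a distinguished vertex whose angle is fixed to $0$. Fields and boundary conditions are represented by edges to this vertex. For $A=(A_e)$ let
$$Z(A)=\int\exp\Big(\sum_eJ_e\cos(\nabla_e\theta+A_e)\Big)d\theta,\qquad F(A)=-\log\frac{Z(A)}{Z(0)} .$$
Let $\la\cdot\ra_A$ be the corresponding expectation, and $Q$ the quadratic form $\Hess F(0)$. For an integer vector $n$ and $\alpha\in\R$, set
$$w(n)=\la\cos n\cdot\theta\ra_0,\qquad\delta(n,\alpha)=w(n)-\la\cos(n\cdot\theta+\alpha)\ra_A .$$
The next lemma comes from Ginibre's duplication of variables. Part (i) is due to [MMP]. Part (ii) is the analogue for rotors of an inequality of Regev and Stephens-Davidowitz for Gaussians on lattices [RS], and we follow their argument.

\begin{lem}\label{dup}
(i) $\delta(n,\alpha)\geq0$. Hence $F(A)$ and $Q(A)$ are nonnegative and nondecreasing in each $J_e$.

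(ii) $\Hess F(A)\leq Q$ for every $A$.

(iii) $\sqrt{\delta(n,\alpha)}\leq\sqrt{\delta(n,0)}+|\alpha|$.

(iv) $\big|w(n')\delta(n,\alpha)-w(n)\delta(n',\alpha')\big|^2\leq\delta(n+n',\alpha+\alpha')\,\delta(n-n',\alpha-\alpha')$.
\end{lem}

\begin{proof}
The map $(\phi,\phi')\mapsto(\theta,\theta')=(\phi+\phi',\phi-\phi')$ preserves the Haar measure. Therefore
\begin{equation}\label{kernel}
Z(B+B')Z(B-B')=\iint\exp\Big(2\sum_eJ_e\cos(\nabla_e\phi+B_e)\cos(\nabla_e\phi'+B'_e)\Big)d\phi\,d\phi' .
\end{equation}
Expanding the exponential shows that this is a positive semidefinite kernel in $(B,B')$. The Cauchy--Schwarz inequality with $2B=A+A'$ and $2B'=A-A'$ gives
$$F(A+A')+F(A-A')-2F(A)\leq2F(A').$$
Since $F$ is even, (ii) follows by letting $A'\to0$.

Now take $B=B'=A/2$ and normalize the integrand of (\ref{kernel}) to a probability measure. Then $\theta$ and $\theta'$ are independent, with expectations $\la\cdot\ra_A$ and $\la\cdot\ra_0$. The bilinear form $(f,g)=\E[f(\phi)g(\phi')]$ is symmetric and positive semidefinite. Let $s_{n,\alpha}(\phi)=\sin(n\cdot\phi+\alpha/2)$. By the product formula for sines and the symmetry $\theta'\to-\theta'$,
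$$2(s_{n,\alpha},s_{n,\alpha})=\delta(n,\alpha),\qquad 2(s_{n+n',\alpha+\alpha'},s_{n-n',\alpha-\alpha'})=w(n')\delta(n,\alpha)-w(n)\delta(n',\alpha').$$
This gives $\delta\geq0$ and (iv). Part (iii) is the triangle inequality for $s_{n,\alpha}=\cos(\alpha/2)s_{n,0}+\sin(\alpha/2)\cos(n\cdot\phi)$. Finally $\partial F/\partial J_e=\delta(\partial e,A_e)$, and $F=0$ when $J=0$.
\end{proof}

We now take for $\Lambda$ either $\T_N$ or a cube with free boundary, with couplings $\beta$ and with a field of strength $\lambda>0$ and direction $\psi_x$. With a slight abuse of notation we write
$$Z(\psi)=\int\exp\Big(\beta\sum_{e\subset\Lambda}\cos\nabla_e\theta+\lambda\sum_x\cos(\theta_x-\psi_x)\Big)d\theta,$$
and we define $F(\psi)$, $Q(\psi)$ and $\la\cdot\ra_\psi$ accordingly. Let $G(x,y)=\la\sin\theta_x\sin\theta_y\ra_0$, which is nonnegative.

\begin{lem}\label{field}
(i) $\lambda\sum_yG(x,y)=\la\cos\theta_x\ra_0$ and $Q(\psi)=\frac{\lambda^2}2\sum_{x,y}(\psi_x-\psi_y)^2G(x,y)$.

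(ii) If $|\psi|_\infty\leq\pi/4$, then $0\leq\chi\cdot\Hess F(\psi)\chi\leq\beta|\nabla\chi|^2$ for all $\chi$, even if the strength of the field depends on the site. For a uniform strength we also have $\Hess F\leq\lambda$.

(iii) If $|\psi|_\infty\leq1/2$, then $|F(\psi)-\frac12Q(\psi)|\leq C\beta|\psi|_\infty^2|\nabla\psi|^2$, where $C$ is universal.

(iv) On the polydisc $\{|h_x^\pm-\lambda|\leq3\lambda/4\}$, the logarithm of the partition function is analytic, and differs from its value at the center by at most $6\lambda|\Lambda|$.
\end{lem}

\begin{proof}
The entries of the Hessian are
$$\partial_x\partial_yF=1_{x=y}\,\lambda\la\cos(\theta_x-\psi_x)\ra_\psi-\lambda^2\Cov_\psi\big(\sin(\theta_x-\psi_x),\sin(\theta_y-\psi_y)\big).$$
Thus $\Hess F\leq\lambda$. The rows sum to zero, because $F$ is unchanged when a constant is added to $\psi$. This proves (i).

For (ii), rotate so that all $\psi_x$ lie in $[0,\pi/2]$, and write $\sin(\theta_x-\psi_x)=\cos\psi_x\sin\theta_x-\sin\psi_x\cos\theta_x$. By Theorem \ref{classical}(ii) the covariances above are nonnegative. The Hessian is then the Laplacian of a weighted graph, so it is nonnegative. The change of variables $\theta\to\theta+\psi$ gives
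\begin{equation}\label{gauge}
Z(\psi)=\int\exp\Big(\beta\sum\cos(\nabla_e\theta+\nabla_e\psi)+\lambda\sum\cos\theta_x\Big)d\theta .
\end{equation}
Differentiating twice and dropping a variance, we get the upper bound. Neither argument uses that $\lambda$ is uniform.

For (iii), let $r=1/|\psi|_\infty\geq2$. By the Lee--Yang theorem, $z\mapsto F(z\psi)$ is analytic for $|z|\leq r$. The Fourier coefficients of $Z$ are nonnegative, and (\ref{gauge}) extends to complex $\psi$. Hence
$$|Z(z\psi)|\leq Z(i\im z\,\psi)\leq Z(0)\exp\Big(\beta\sum_e\big(\cosh(\im z\,\nabla_e\psi)-1\big)\Big)\leq Z(0)e^{C\beta r^2|\nabla\psi|^2}.$$
By the Borel--Carath\'eodory inequality, the $j$-th Taylor coefficient of $F(z\psi)$ is at most $C\beta r^{2-j}|\nabla\psi|^2$ in absolute value. The odd ones vanish, and we sum over $j\geq4$.

For (iv), on the open polydisc of radius $\lambda$ the partition function does not vanish, and its modulus is at most $e^{\lambda|\Lambda|}$ times its value at the center. We apply the Borel--Carath\'eodory inequality on each complex line through the center.
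\end{proof}

\subsection{Profiles under admissible measures}

Let $S^{N,k}$ be the step function whose value at $x$ is the average of $e^{i\theta_{x+y}}$ over $y\in\Lambda_k$. For a local function $g$, we write $g_z$ for its translate by $z$.

\begin{lem}\label{profiles}
Assume that $\beta>\beta_c$, that the pressure is differentiable at $\beta$, and that $\nu_N$ is admissible.

(i) Let $g(\theta)$ be continuous, local, invariant under rotations and odd under $\theta\to-\theta$. For every $j\geq1$,
$$\lim_{k\to\infty}\limsup_N\ N^{-d}\sum_x\int\Big|k^{-d}\sum_{y\in\Lambda_k}g_{x+jy}\Big|^2d\nu_N=0 .$$

(ii) $\lim_{k,R\to\infty}\limsup_N\int\|S^{N,k}-\Pi_RS^N\|^2d\nu_N=0$.

(iii) Every limit in law $S$ of $S^N$ belongs to $\cM$ almost surely, and
$$\frac\beta2\,\E\|\nabla S\|^2\leq\limsup_NN^{2-d}\Ent(\nu_N|\rho_N).$$
\end{lem}

\begin{proof}
The entropy is $o(N^d)$. By the variational principle [Ge, Chapter 15], every local limit of the translation averages of $\nu_N$ is a Gibbs state, hence a mixture of rotations of $\la\cdot\ra^+$. This last state is mixing, since it is extremal, and $\la g\ra^+=0$. The mean ergodic theorem gives (i), and also
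\begin{equation}\label{modulus}
\lim_{k\to\infty}\limsup_N\int\big\|\,|S^{N,k}|-m\big\|^2d\nu_N=0 .
\end{equation}

For $q\in(-N/2,N/2]^d\setminus\{0\}$, let
$$\tilde S(q)=N^{-d}\sum_xe^{i\theta_x}e^{-2\pi iq\cdot x/N},\qquad v_q^{-1}=4\beta N^d\sum_i\sin^2(\pi q_i/N)\geq16\beta N^{d-2}|q|^2 .$$
We linearize the squares with Gaussian variables and use Theorem \ref{classical}(iv). For $0\leq2c_qv_q<1$ this gives
$$\int\exp\Big(\sum_qc_q|\tilde S(q)|^2\Big)d\rho_N\leq\prod_q(1-2c_qv_q)^{-1}.$$
Take $c_q=(1-\eps)/(2v_q)$ for $|q|\leq R$ and $c_q=0$ otherwise. The entropy inequality gives the bound in (iii), after letting $N\to\infty$, $\eps\to0$ and $R\to\infty$. Take next $c_q=\beta R^2N^{d-2}$ for $R<|q|\leq N/\sqrt k$. Since $d\geq3$, we get
$$\int\sum_{R<|q|\leq N/\sqrt k}|\tilde S(q)|^2\,d\nu_N\leq CR^{-2}+Ck^{-(d-2)/2}.$$
The Fourier multiplier of the average over $\Lambda_k$ is bounded by $1$. It tends to $1$ for fixed $q$, and is at most $C/\sqrt k$ for $|q|>N/\sqrt k$. This proves (ii). Finally (ii) and (\ref{modulus}) imply $|S|=m$.
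\end{proof}

In particular, under $\rho_N$ the profile converges in law to a constant $me^{i\alpha}$, with $\alpha$ uniform.

\begin{lem}\label{positive}
Let $\beta_0>\beta_c$ be a point where the pressure is differentiable. For every $j$ there is $c_j>0$ such that, for $N$ large, the model on $\T_N$ with $\beta\geq\beta_0$ and $\lambda\geq N^{-2}$ satisfies $w(n)\geq c_j$ whenever $|n|_1\leq j$.
\end{lem}

\begin{proof}
By Theorem \ref{classical}(i) we may take $\beta=\beta_0$ and $\lambda=N^{-2}$. By convexity in $\lambda$ and the observation above,
$$\la\cos\theta_0\ra_0\geq N^{2-d}\log\int e^{\lambda\sum\cos\theta_x}d\rho_N\geq m-o(1).$$
Local limits of $\la\cdot\ra_0$ are translation invariant Gibbs states without field. By Theorem \ref{FP}, $\la\cdot\ra_0$ therefore converges locally to $\la\cdot\ra^+$.

Next we check that $w^+(n)=\la\cos n\cdot\theta\ra^+$ is positive for every $n$. Let $w^e\geq0$ be the same quantity with the edge $e$ removed. All Fourier coefficients $I_i$ of $e^{\beta\cos}$ are positive, and $w^+(n)$ is a positive multiple of $\sum_iI_i\,w^e(n+i\partial e)$. Hence the property $w^+(n)>0$ is unchanged when $\partial e$ is added to $n$, and it depends only on $\sum n_x$. It holds for a sum of distant unit charges of the same sign, because $\la\cdot\ra^+$ is mixing and $m>0$.

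Suppose that $w(n_N)\to0$ along a subsequence, with $|n_N|_1\leq j$. After a further extraction, $n_N$ is a sum of translates of fixed vectors $n^1,\dots,n^s$, at mutual distances tending to infinity. Condition on the spins outside boxes of radius $r$ around these translates. The factors of $e^{in_N\cdot\theta}$ become independent, and their conditional expectations are continuous local functions. By tail triviality of $\la\cdot\ra^+$ and local convergence, these functions tend to $w^+(n^i)$ in $L^1$ when $N\to\infty$ and then $r\to\infty$. So $w(n_N)\to\prod w^+(n^i)>0$, a contradiction.
\end{proof}

\subsection{The coarse-grained Hamiltonian}

Under $\rho_N$, the density of $\theta_\Gamma$ is proportional to $e^{-\cW}$, where
$$\cW(\theta)=\sum_{\text{cubes }\Lambda}W_\Lambda(\theta)-\beta\sum_{e\subset\Gamma}\cos\nabla_e\theta .$$
Let $\hat S(\theta)\in\B$ be the conditional expectation of $S^N$ given $\theta_\Gamma$.

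\begin{lem}\label{coarse}
Fix $\ell$ and a smooth function $\varphi$.

(i) $J_{N,\ell}(\varphi)=N^{2-d}\frac d{dt}\big|_{t=0}\cW(\theta+t\varphi)$. Uniformly in $\theta$ and $t$, and with $C$ independent of $\ell$,
$$\frac{d^2}{dt^2}\cW(\theta+t\varphi)\leq N^{d-2}\big(\Upsilon_\ell\|\nabla\varphi\|^2+C/\ell+o(1)\big).$$

(ii) $\hat S(\theta+\varphi)-e^{i\varphi}\hat S(\theta)\to0$ uniformly. For $\eps>0$ and any $\theta_\Gamma$, the conditional probability that $\operatorname{dist}(S^N,\hat S)>\eps$ is at most $Ce^{-cN^d}$.
\end{lem}

\begin{proof}
The identity follows by shifting the spins inside the cubes by $t\varphi$ as well. By Lemma \ref{dup}(ii), $\Hess W_\Lambda(\theta)\leq\Hess W_\Lambda(0)$. Constants are in the kernel of the latter form. By the symmetries of the cube, its value on $x\mapsto b\cdot x$ is $\Upsilon_\ell\ell^d|b|^2$. On each cube $\varphi$ is affine up to $O(\ell^2/N^2)$, and the proportion of edges contained in $\Gamma$ is $O(1/\ell+\ell/N)$. This proves (i).

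On a cube and its boundary, $\varphi$ is constant up to $O(\ell/N)$, so the first part of (ii) follows from rotation invariance. The second part is Hoeffding's inequality, since the cubes are independent given $\theta_\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upsilon}]
By Lemma \ref{dup}(i), $\Upsilon_\ell$ is nonnegative and nondecreasing in $\beta$. The change of variables used in (\ref{gauge}) gives $\Upsilon_\ell\leq\beta(1+1/\ell)$. Now coarse-grain a large cube $\Lambda_L$ in the same way as the torus, so that $e^{-W_{\Lambda_L}(tx_1)}=\int e^{-\cW(\theta+tx_1)}d\theta_\Gamma$. We differentiate twice, drop a variance and bound the Hessian of $\cW$ as above. This yields $\Upsilon_L\leq\Upsilon_\ell+C/\ell+C\ell/L$, so the limit exists.

For the lower bound, draw $\theta_\Gamma$ from $\rho_N$, add $\varphi$ to it, and fill the cubes according to the conditional law. The relative entropy of the resulting measure is $\int(\cW(\theta+\varphi)-\cW(\theta))d\rho_N$. Since $J_{N,\ell}$ has mean zero, this is at most $\frac12N^{d-2}(\Upsilon_\ell\|\nabla\varphi\|^2+C/\ell+o(1))$. By Lemma \ref{coarse}(ii), the profile converges in law to $me^{i(\alpha+\varphi)}$. We apply Lemma \ref{profiles}(iii) and let $\ell\to\infty$.
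\end{proof}

\subsection{Stiffness in a vanishing field}

From now on $\beta$ is regular. For the model on $\T_N$ with field $\lambda$, and for $\kappa\in\{2\pi,4\pi,\dots\}$, set
$$Y_N=\frac{N^2\lambda^2}{\kappa^2}\sum_y\big(1-\cos(\kappa y_1/N)\big)G(0,y).$$
If $\psi_x=t\cos(\kappa x_1/N)$, then $Q(\psi)=(1+o(1))Y_N|\nabla\psi|^2$ by Lemma \ref{field}(i). So $Y_N$ is the stiffness measured by twisting the field.

\begin{prop}\label{stiff}
There is $C$, depending only on $\beta$ and $d$, such that for $K\geq\kappa^2$ and $\lambda=K/N^2$,
$$\liminf_NY_N\geq\Upsilon-C\kappa/\sqrt K .$$
\end{prop}

We first treat a much stronger field, for which correlations have a short range. We then lower the field and compensate by a small increase of $\beta$. Differentiating a twisted free energy in $\beta$ is an idea of Lebowitz and Pfister [LP], and comparing two partial derivatives along a curve is familiar from [AG].

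\begin{proof}
Fix $\beta_0\in(\beta_c,\beta)$ as in Lemma \ref{positive}, and $t\in(0,\pi/8]$. Let $\psi_x=t\cos(\kappa x_1/N)$, and write $F(\beta',\lambda)$ for the value of $F(\psi)$ at coupling $\beta'\in[\beta_0,\beta]$.

\step{1} We show that there is $\eta>0$ such that, for fixed $\beta'$ and $\lambda=N^{-\eta}$,
\begin{equation}\label{strong}
\liminf_NY_N\geq\Upsilon(\beta').
\end{equation}
The decay of correlations follows from the argument of Penrose and Lebowitz [PL]. Regard $G(0,y)$ as the second derivative of the logarithm of the partition function in $h^2_0$ and $h^2_y$, at a uniform field $h^1=z$. By Lemma \ref{field}(iv), centered at $|z|$, it is analytic and bounded by $CN^d/|z|$ in the sector $|\arg z|\leq1/4$. For real $z$ larger than some $\lambda_1>1$, the conditional law of a spin is concentrated near $0$ whatever its neighbors. Dobrushin's condition then holds with constant $1/2$, and $G(0,y)\leq C2^{-|y|}$ [Ge, Chapter 8].

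In the variable $\log z$, we apply the two-constants theorem to the rectangle $(\log\lambda-1,\log\lambda_1+2)\times(-\frac14,\frac14)$, slit along $[\log\lambda_1,\log\lambda_1+1]$. By Harnack's inequality, the harmonic measure of the slit seen from $\log\lambda$ is at least $c\lambda^C$. Therefore
$$G(0,y)\leq CN^d\lambda^{-1}\exp(-c\lambda^C|y|)\qquad(\lambda\leq1).$$
If $\eta$ is small, it follows that $G(0,y)\leq N^{-10d}$ for $|y|\geq N^{1/(4d+8)}$ and $N$ large. In particular,
$$\sum_y(1+|y|^2)G(0,y)\leq CN^{1/4},\qquad Y_N=(1+o(1))\frac{\lambda^2}2\sum_yy_1^2G(0,y)+o(1).$$

Let $L=\lfloor\sqrt N\rfloor$, and let $G^w$ be the function $G$ for the cube $\Lambda_L$ with boundary condition $0$ and field $\lambda$. This model is obtained from the torus by sending the field to infinity outside $\Lambda_L$. Thus $0\leq G^w\leq G$, by Theorem \ref{classical}(ii). Twist both the boundary condition and the field by $x_1$. By Lemma \ref{dup}(i), the corresponding value of $Q$ is at least its value without field, which is $L^d\Upsilon_L(\beta')$. It is given by the formula of Lemma \ref{field}(i), in which each boundary edge counts as an additional field of strength $\beta'$. There are $O(L^{d-1})$ such edges, so
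$$L^d\Upsilon_L(\beta')\leq L^d\,\frac{\lambda^2}2\sum_yy_1^2G(0,y)+CL^{d-1}N^{1/4}.$$
This proves (\ref{strong}).

\step{2} Let now $K/N^2\leq\lambda\leq N^{-\eta}$. Set $\eps=\eta/10$ and $\ell=\lceil\lambda^{-2/5}\rceil$. Below, $C'$ may depend on $\kappa$ and $t$, while $C$ does not. Neither depends on $K$, $\lambda$ or $\beta'$.

Let $\zeta_x=e^{i(\theta_x-\psi_x)}$ under $\la\cdot\ra_\psi$, and $\zeta_x=e^{i\theta_x}$ under $\la\cdot\ra_0$. Let $M_z$ be the average of $\zeta$ over $z+\Lambda_\ell$. Write $m_0=\la\cos\theta_0\ra_0\geq c_1$ and $m_z^\psi=\re\la M_z\ra_\psi$. We have $m_z^\psi\leq m_0$ by Lemma \ref{dup}(i). We also have $m_z^\psi\geq0$, by Theorem \ref{classical}(ii) after a rotation. Hence
\begin{equation}\label{split}
m_0\,\partial_\lambda F=\sum_zm_0(m_0-m_z^\psi)\leq\sum_z\big(m_0^2-(m_z^\psi)^2\big)=\mathrm{I}+\mathrm{II}+\mathrm{III},
\end{equation}
where
$$\mathrm I=\sum_z\big(\la|M_z|^2\ra_0-\la|M_z|^2\ra_\psi\big),\qquad\mathrm{II}=\sum_z\big(\Var_\psi M_z-\Var_0M_z\big),\qquad\mathrm{III}=\sum_z\big(\im\la M_z\ra_\psi\big)^2 .$$
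The next three steps bound these terms.

\step{3} Let $\mathcal E=\partial_{\beta'}F+N^{d-2}$, which is at least $N^{d-2}$. We claim that
\begin{equation}\label{boundI}
\mathrm I\leq C'N^\eps\ell^2\mathcal E .
\end{equation}
Let $\bar\delta(n)$ be the sum of $\delta(n',-n'\cdot\psi)$ over the $N^d$ translates $n'$ of $n$. Since $\partial_{\beta'}F=\sum_e\delta(\partial e,0)$, Lemma \ref{dup}(iii) gives $\bar\delta(\pm\partial e)\leq C'\mathcal E$. Let $\mathcal N_j$ be the set of integer vectors supported in $\Lambda_\ell$, with $\sum n_x=0$ and $|n|_1\leq2^j$. Let $\delta_j$ be the maximum of $\bar\delta$ on $\mathcal N_j$. The term I is an average of numbers $\bar\delta(1_x-1_y)$, so $\mathrm I\leq\delta_1$.

Suppose that $n,n'\in\mathcal N_j$ and $n-n'=\pm\partial e$. Then $n+n'\in\mathcal N_{j+1}$. We sum Lemma \ref{dup}(iv) over translates, using the Cauchy--Schwarz inequality and Lemma \ref{positive}, to get
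$$\Big|\frac{\bar\delta(n)}{w(n)}-\frac{\bar\delta(n')}{w(n')}\Big|\leq C'_j\sqrt{\delta_{j+1}\mathcal E}.$$
Every $n\in\mathcal N_j$ is joined to $0$ inside $\mathcal N_j$ by at most $2^jd\ell$ such moves: bring each positive unit charge to a negative one. Since $w\leq1$ and $\bar\delta(0)=0$, the numbers $X_j=\delta_j/(\ell^2\mathcal E)$ satisfy $X_j\leq C'_j\sqrt{X_{j+1}}$. They are also bounded by $2N^2$, because $\delta\leq2$. After $j$ iterations, $X_1\leq C'_j(2N^2)^{2^{-j}}$. A fixed large $j$ gives (\ref{boundI}).

\step{4} We claim that
\begin{equation}\label{boundII}
\mathrm{II}\leq C'N^{d-2+\eps}\lambda^{-2}\ell^{-d}.
\end{equation}
Let $\chi$ be a real function with $|\chi|_\infty\leq1$, and let $\omega\in\{1,i\}$. Let $U_\psi(s)$ be the logarithm of the partition function when $s\lambda\sum\chi_x\re(\omega e^{i(\theta_x-\psi_x)})$ is added to the exponent of $Z(\psi)$. Set
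$$g(s)=2U_0(s)-U_\psi(s)-U_{-\psi}(s).$$
For real $|s|\leq1/4$, the added term changes the strengths of the fields, and turns their directions by less than $\pi/8$. These changes are the same in the three terms. So $g(s)$ is a second difference to which Lemma \ref{field}(ii) applies, and $0\leq g(s)\leq\beta|\nabla\psi|^2\leq C'N^{d-2}$. For complex $|s|\leq1/4$ we have $|h_x^\pm-\lambda|\leq(\frac14+\frac\pi8)\lambda$, and Lemma \ref{field}(iv) gives $|g(s)|\leq24N^d$.

Near the origin, the harmonic measure of the diameter in each half-disc is at least $1-\eps/4$. By the two-constants theorem and Cauchy's estimate, $|g''(0)|\leq C'N^{d-2+\eps/2}$. By the symmetry $\theta\to-\theta$,
$$g''(0)=-2\lambda^2(\Var_\psi-\Var_0)\Big(\sum_x\chi_x\re(\omega\zeta_x)\Big).$$
We add the two choices of $\omega$ and use homogeneity in $\chi$. For every real $\chi$, this gives
$$(\Var_\psi-\Var_0)\Big(\sum_x\chi_x\zeta_x\Big)\leq C'|\chi|_\infty^2\lambda^{-2}N^{d-2+\eps/2}.$$
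Now take $\chi=\ell^{-d/2}\sum_z\epsilon_z1_{z+\Lambda_\ell}$, with independent random signs $\epsilon_z$. The mean of the left-hand side is $\ell^d\,\mathrm{II}$. The mean of $|\chi|_\infty^2$ is at most $C\log N$, by Hoeffding's inequality. This proves (\ref{boundII}).

\step{5} We claim that
\begin{equation}\label{boundIII}
\mathrm{III}\leq C\,\frac\kappa N\,\lambda^{-3/2}|\nabla\psi|^2 .
\end{equation}
Let $f_x=\partial F/\partial\psi_x=-\lambda\im\la\zeta_x\ra_\psi$, so that $\mathrm{III}\leq\lambda^{-2}|f|^2$. We have $f=H\psi$, where $H$ is the average of $\Hess F$ on the segment from $0$ to $\psi$. By translation invariance, $f(\cdot+z)-f=H_z(\psi(\cdot+z)-\psi)$ for another such average $H_z$. These matrices obey the bounds of Lemma \ref{field}(ii). If $A_r$ is the operator of averaging over cubes of side $r$, then
$$|A_rf|^2=\psi\cdot HA_r^*A_rf\leq\beta|\nabla\psi|\,|\nabla A_r^*A_rf|\leq\frac Cr|\nabla\psi|\,|A_rf| ,$$
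$$|f(\cdot+z)-f|^2\leq\lambda\beta\,|\nabla(\psi(\cdot+z)-\psi)|^2\leq\lambda\beta\,(\kappa|z|/N)^2|\nabla\psi|^2 .$$
Hence $|f|^2\leq C(r^{-2}+\lambda r^2\kappa^2N^{-2})|\nabla\psi|^2$. We choose for $r$ the integer part of $(N/(\kappa\sqrt\lambda))^{1/2}$, which lies between $1$ and $N$, and obtain (\ref{boundIII}).

\step{6} Since $d\geq3$, both $\ell^2$ and $\lambda^{-2}\ell^{-d}$ are at most $4\lambda^{-4/5}$. So (\ref{split}) becomes
$$\partial_\lambda F\leq C'N^\eps\lambda^{-4/5}\big(\partial_{\beta'}F+N^{d-2}\big)+C\,\frac\kappa N\,\lambda^{-3/2}|\nabla\psi|^2 .$$
We integrate along the curve $d\beta'/d\lambda=-C'N^\eps\lambda^{-4/5}$, from the point $(\beta,K/N^2)$ up to $\lambda=N^{-\eta}$. Since $\eps<\eta/5$, the coupling decreases by $o(1)$ along the way. As $F$ is nondecreasing in the coupling, for every fixed $\beta'\in[\beta_0,\beta)$ we get
$$F(\beta,K/N^2)\geq F(\beta',N^{-\eta})-C\frac{\kappa}{\sqrt K}|\nabla\psi|^2-o(N^{d-2}).$$
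We apply Lemma \ref{field}(iii) on both sides and use (\ref{strong}). At the point $(\beta,K/N^2)$, this yields
$$\liminf_NY_N\geq\Upsilon(\beta')-C\kappa/\sqrt K-Ct^2 .$$
It remains to let $t\downarrow0$ and $\beta'\uparrow\beta$, using the left-continuity of $\Upsilon$.
\end{proof}

\subsection{The cost of a profile}

\begin{prop}\label{cost}
For $S\in\cM$ and $\eps>0$, there is a neighborhood $U$ of $S$ in $\B$ such that
$$\limsup_NN^{2-d}\log\rho_N(S^N\in U)\leq-\frac\Upsilon2\|D(S)\|^2+\eps .$$
\end{prop}

\begin{proof}
Let $j$ and $n$ be large integers. Set
$$\kappa=2\pi j^2n,\qquad K=j^2\kappa^2,\qquad\lambda=K/N^2,\qquad L=\lfloor N/n\rfloor .$$
In this proof $C$ does not depend on $j$ or $n$. We keep the notation $G$ and $m_0$ for the torus. Local limits of the state on the torus are translation invariant Gibbs states without field, so $\limsup m_0\leq m$.

\step{1} We show that the cube $\Lambda_L$ with free boundary satisfies
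\begin{equation}\label{free}
\liminf_NL^{-d}Q(x_1)\geq\Upsilon-C/j .
\end{equation}
Let $G^f$ and $G^w$ be the functions $G$ for this cube, with free boundary and with boundary condition $0$. By Theorem \ref{classical}, $0\leq G^w\leq\min(G^f,G)$, and the magnetization $m_x^w$ for the boundary condition $0$ is at least $m_0$.

Let $\chi_x=\min(1,\sqrt\lambda\operatorname{dist}(x,\Lambda_L^c))$. With boundary condition $0$, let $X$ be the derivative of the energy in the direction $\chi$, and let $X'=\lambda\sum\sin\theta_x$. Integration by parts gives
$$\la XX'\ra=\lambda\sum\chi_xm_x^w,\qquad\la X^2\ra\leq\beta|\nabla\chi|^2+\lambda\sum\chi_x^2m_x^w .$$
Since $L\sqrt\lambda\geq j^3$ for $N$ large, we obtain
$$\lambda^2\sum_{x,y}G^w(x,y)=\la X'^2\ra\geq2\la XX'\ra-\la X^2\ra\geq\lambda L^d(m_0-Cj^{-3}).$$
On the torus, $\lambda\sum_yG(x,y)=m_0$. Extending $G^w$ by zero, we deduce that the nonnegative function $\lambda^2(G-G^w)$ has total mass at most $C\lambda L^dj^{-3}$ on $\Lambda_L\times\T_N$. As $s^2/2\geq1-\cos s$, Lemma \ref{field}(i) gives
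$$Q(x_1)\geq\frac{N^2\lambda^2}{\kappa^2}\sum_{x,y}\Big(1-\cos\frac{\kappa(x_1-y_1)}N\Big)G^w(x,y)\geq L^d\Big(Y_N-\frac{CK}{\kappa^2j^3}\Big).$$
Now (\ref{free}) follows from Proposition \ref{stiff}.

\step{2} Divide $\T^d$ into $n^d$ cubes of side $1/n$, and write $S=me^{i\vartheta}$ on each of them. Let $b$ be the function equal on each cube to the mean of $D(S)$, or to $0$ if the norm of this mean exceeds $\sqrt n$. Then $b\to D(S)$ in $L^2$ as $n\to\infty$. Let $\psi$ be affine on each cube, with slope $b$ and with the same mean as $\vartheta$. By Poincar\'e's inequality,
\begin{equation}\label{approx}
K\Big(m-\re\int Se^{-i\psi}\Big)\leq CKn^{-2}\|D(S)-b\|^2\leq Cj^6\|D(S)-b\|^2 .
\end{equation}

Each macroscopic cube contains a translate of $\Lambda_L$. By Lemma \ref{dup}(i), the quantity $F(\psi)$ on the torus decreases if we remove the edges that lie in none of these translates. It then becomes a sum over free cubes. In each of them $\psi$ is within $C/\sqrt n$ of a constant, and $Q(b\cdot x)=|b|^2Q(x_1)$ by symmetry. Lemma \ref{field}(iii) and (\ref{free}) give
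$$\liminf_NN^{2-d}F(\psi)\geq\tfrac12\big(\Upsilon-C/j-C/n\big)\|b\|^2 .$$
We choose $j$ and then $n$, so that this is at least $\frac\Upsilon2\|D(S)\|^2-\eps/2$ and so that (\ref{approx}) is less than $\eps/2$. Let $U$ be the set of $S'\in\B$ with $K(m-\re\int S'e^{-i\psi})<\eps/2$. When $S^N\in U$,
$$\lambda\sum_x\cos(\theta_x-\psi_x)\geq N^{d-2}\big(Km-\eps/2-o(1)\big).$$
On the other hand, by convexity in $\lambda$,
$$\int e^{\lambda\sum\cos(\theta_x-\psi_x)}d\rho_N=e^{-F(\psi)}\int e^{\lambda\sum\cos\theta_x}d\rho_N\leq e^{-F(\psi)+Km_0N^{d-2}}.$$
Chebyshev's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{current}]
Write $\Psi(S)=\int D(S)\cdot\nabla\varphi$ and $J=J_{N,\ell}(\varphi)$. Fix $\eps,M>0$ and set $t=(M+2)/\eps$. By Lemma \ref{coarse}(i), if $\ell$ is large enough and then $N$ is large enough,
\begin{equation}\label{parabola}
\cW(\theta+t\varphi)-\cW(\theta)\leq N^{d-2}\Big(tJ+\frac\Upsilon2t^2\|\nabla\varphi\|^2+1\Big)\qquad\text{for all }\theta .
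\end{equation}
Let $S\in\cM$, let $U$ be a small neighborhood of $S$, and consider the event
$$E=\{\hat S\in U,\ J\leq\Upsilon\Psi(S)-\eps\},$$
which depends only on $\theta_\Gamma$. By Lemma \ref{coarse}(ii), $\hat S$ is close to $e^{it\varphi}S$ on the shifted event $E+t\varphi$. By the same lemma, $\hat S$ and $S^N$ can be interchanged at the exponential scale $N^{d-2}$. Proposition \ref{cost} therefore gives, for $U$ small enough,
$$\limsup_NN^{2-d}\log\rho_N(E+t\varphi)\leq-\frac\Upsilon2\|D(S)+t\nabla\varphi\|^2+1 .$$
By (\ref{parabola}) and a change of variables,
$$\rho_N(E)\leq\rho_N(E+t\varphi)\exp\Big[N^{d-2}\Big(t\Upsilon\Psi(S)-t\eps+\frac\Upsilon2t^2\|\nabla\varphi\|^2+1\Big)\Big].$$
When we combine the two bounds, the terms in $t^2$ and in $t\Psi(S)$ cancel. We are left with $\limsup N^{2-d}\log\rho_N(E)\leq2-t\eps=-M$. The same argument applies to $-\varphi$. Thus, for $\ell$ large independently of $S$, each $S\in\cM$ has an open neighborhood $U_S$ such that
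\begin{equation}\label{super}
\limsup_NN^{2-d}\log\rho_N\big(S^N\in U_S,\ |J-\Upsilon\Psi(S)|\geq\eps\big)\leq-M .
\end{equation}

The set $\cM_r=\{S\in\cM:\|\nabla S\|\leq r\}$ is compact in $\B$. The function $\Psi\circ\Pi_R$ is continuous on $\B$. On $\cM_r$, an integration by parts gives
$$|\Psi(\Pi_RS)-\Psi(S)|\leq C(1+r)\|S-\Pi_RS\|\leq C(1+r)^2/R .$$
Take $R$ so large that this is less than $\eps$. We shrink $U_S$ so that $\Psi\circ\Pi_R$ varies by less than $\eps$ on it, and we cover $\cM_r$ by finitely many of these sets. By Lemma \ref{profiles}(iii), $S^N$ falls outside their union with $\nu_N$-probability at most $C/r^2+o(1)$. With (\ref{super}) and the entropy inequality,
$$\limsup_N\nu_N\big(|J-\Upsilon\Psi(\Pi_RS^N)|>(1+2\Upsilon)\eps\big)\leq C_0/M+C/r^2 .$$
This gives convergence in probability.

To conclude, we bound the second moments uniformly in $\ell$ and $R$. We have $|\Psi(\Pi_RS^N)|\leq C\|\nabla\Pi_RS^N\|$, which is controlled by Lemma \ref{profiles}(iii). Next, $V(\theta+s\varphi)\leq V(\theta)+N^{d-2}(sJ_N+Cs^2)$ for every real $s$. Integrating, we get $\int e^{-sN^{d-2}J_N}d\rho_N\leq e^{Cs^2N^{d-2}}$. The same holds for $J$ by Jensen's inequality. Hence $\int e^{cN^{d-2}J^2}d\rho_N\leq2$, and $\int J^2d\nu_N\leq C$.
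\end{proof}

\section{Application to the Rotor Dynamics}

We fix $T>0$ and drop the index $N$ from $\sigma$, $\gamma$ and $\tau$. By (\ref{rates}),
\begin{equation}\label{scales}
\gamma\to0,\qquad\sigma\tau\to\infty,\qquad\tau/(\sigma N^2)\to0 .
\end{equation}
We write $\E$ for the expectation under the accelerated process on $[0,T]$, and $\E^{eq}$ when it starts from $\mu_N$. The relative entropy of the two path measures is at most $C_0N^{d-2}$, and the same holds for their marginals. By convexity, the law $\bar\nu_N$ of $\theta$ at a uniformly chosen time is admissible. The entropy inequality also gives $\E|p(t)|^2\leq CN^d$. In this section $\la f,g\ra=\int_0^T\int_{\T^d}fg$.

\subsection{Estimates on the momenta}

\begin{lem}\label{momenta}
(i) Let $h(p)$ be a local function of at most quadratic growth, with Gaussian mean zero and Gaussian $L^4$ norm $\|h\|_4$. Let $c_z(\theta)$ be functions bounded by $1$. At any time,
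$$\E\Big|\sum_zc_zh_z\Big|\leq C\|h\|_4\Big(N^{d-2}\,\E\sum_zc_z^2\Big)^{1/2}+CN^{d-2},$$
where $C$ depends on $h$ only through its support and its growth bound.

(ii) Let $B_e(t,\theta,p)$ be continuous, with $B_e^e=-B_e$ and $\E\int_0^T\sum_eB_e^2\,dt\leq CN^d$. Then
$$\E\Big|\int_0^T\sum_eB_e\,dt\Big|\leq CN^{d-1}(\sigma\tau)^{-1/2}.$$

(iii) Let $c^1,\dots,c^n$ be bounded functions on $[0,T]\times\T^d$, whose values at time $t$ may depend on $\theta(t)$. For $\delta>0$, there is a random variable $M\geq0$ with $\E M\leq C+CN^{2-d}\log n$ such that
$$|\la P^N,c^i\ra|\leq\delta M+C\|c^i\|^2/\delta\qquad\text{for all }i .$$
Here $C$ depends only on $C_0$ and $T$. In particular $\E|\la P^N,c\ra|\leq C(\E\|c\|^2)^{1/2}$.
\end{lem}

\begin{proof}
For $|s|$ small, the Gaussian mean of $e^{sh}$ is at most $\exp(Cs^2\|h\|_4^2)$. We split $\T_N$ into a bounded number of classes, in each of which the $h_z$ are independent, and use H\"older's inequality at fixed $\theta$. For $|s|\leq s_0$ this gives
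$$\int\exp\Big(s\sum c_zh_z-Cs^2\|h\|_4^2\sum c_z^2\Big)d\mu_N\leq1 .$$
Part (i) follows from the entropy inequality, by optimizing over $s$.

For the other parts we use the Feynman--Kac bound (see [KL, Appendix 1.7]). Since $\mathcal A$ is antisymmetric, a bounded function $U(t,\theta,p)$ satisfies $\E^{eq}\exp\int_0^TU\,dt\leq1$ as soon as, for all $t$ and $g$,
\begin{equation}\label{FK}
\int Ug^2d\mu_N\leq\tau\int\Big(\frac\sigma2\sum_e(g^e-g)^2+\gamma|\nabla_pg|^2\Big)d\mu_N .
\end{equation}
If $B_e$ is bounded, its antisymmetry gives
$$\int B_eg^2d\mu_N=\int B_eg(g-g^e)\,d\mu_N\leq\frac12\int\big((g^e-g)^2+B_e^2g^2\big)d\mu_N .$$
So $U=\sigma\tau\sum(sB_e-s^2B_e^2/2)$ satisfies (\ref{FK}) for every real $s$. The resulting exponential bound extends to unbounded $B_e$ by symmetric truncation and Fatou's lemma. The entropy inequality with $s=\pm N^{-1}(\sigma\tau)^{-1/2}$ proves (ii).

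For (iii) we may assume that the functions are real. It is enough to show that
\begin{equation}\label{expP}
\E^{eq}\exp\big[N^{d-2}\big(\la P^N,c\ra-C\|c\|^2\big)\big]\leq1 .
\end{equation}
Indeed, we then take for $M$ the maximum of $\la P^N,c\ra-C\|c\|^2$ over $c\in\{0,\pm c^i/\delta\}$, and use the entropy inequality. Let $c_x$ be the cell averages of $c$, so that $N^{d-2}\la P^N,c\ra=\tau N^{-2}\int_0^T\sum c_xp_x\,dt$. If $\gamma N\leq1$, then $\tau\leq2N$, and (\ref{expP}) follows from Jensen's inequality in time and a Gaussian integration. If $\gamma N>1$, then $\tau\leq2\gamma N^2$. A Gaussian integration by parts gives
$$\frac\tau{N^2}\int\sum_xc_xp_x\,g^2d\mu_N=\frac{2\tau}{N^2}\int\sum_xc_x\,g\,\partial_{p_x}g\,d\mu_N\leq\int\Big(\tau\gamma|\nabla_pg|^2+\frac2{N^2}\sum_xc_x^2g^2\Big)d\mu_N .$$
The resulting inequality remains true if $p_x$ is replaced by the bounded function $p_x\chi(p_x)-\chi'(p_x)$, for a smooth cutoff $0\leq\chi\leq1$. We apply (\ref{FK}) and remove the cutoff by Fatou's lemma.
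\end{proof}

\subsection{Two replacement estimates}

The first estimate says that the dynamics averages the current inside the cubes. The noise does not act on the angles, and we reach them through functions that are linear in the momenta, as in [FFL].

\begin{prop}\label{BG}
For $\ell$ fixed, $\varphi$ smooth and $\chi\in C^1([0,T])$,
$$\E\Big|\int_0^T\chi(t)\big(J_N(\varphi)-J_{N,\ell}(\varphi)\big)dt\Big|\longrightarrow0 .$$
\end{prop}

\begin{proof}
Let $\Lambda=\Lambda_\ell$. The difference $J_N-J_{N,\ell}$ is a sum, over the edges $e$ that meet $\Lambda$, of terms $N^{1-d}\sum_zb_zr_z$. Here $r$ is $\beta\sin\nabla_e\theta$ minus its conditional expectation given the spins outside $\Lambda$. The coefficient $b_z$ is $N\nabla_{e+z}\varphi$ if $\Lambda+z$ is one of the cubes, and $0$ otherwise. We treat one such term.

\step{1} For each boundary condition, the elliptic equation
$$\sum_{x\in\Lambda}\big(\partial_{\theta_x}^2\Phi-\partial_{\theta_x}V\,\partial_{\theta_x}\Phi\big)=r$$
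on the compact manifold $(\R/2\pi\Z)^\Lambda$ has a unique solution with conditional mean zero. It is a smooth local function of all the angles. By uniqueness it is rotation invariant and odd, like $r$, and so are its second derivatives. With $H=\sum_{x\in\Lambda}p_x\partial_{\theta_x}\Phi$, we have
\begin{equation}\label{fd}
r=\mathcal AH-\sum_{x\in\Lambda}\sum_y(p_xp_y-1_{x=y})\,\partial_{\theta_x}\partial_{\theta_y}\Phi .
\end{equation}

The function $\mathcal H=N^{1-d}\sum b_zH_z$ has the form $N^{1-d}\sum c_x(\theta)p_x$, with bounded $c_x$. By Lemma \ref{momenta}(i), $\E|\mathcal H|\leq C$ at all times. We write $\mathcal A\mathcal H=\mathcal L\mathcal H-\sigma\mathcal S\mathcal H+\gamma\mathcal H$. The martingale associated with $\mathcal H$ has variance at most $C\tau N^{2-d}$. Since the generator of the process is $\tau\mathcal L$, Dynkin's formula gives $\E|\int\chi\,\mathcal L\mathcal H\,dt|\leq C\tau^{-1/2}$. The contribution of $\sigma\mathcal S\mathcal H$ is $O((\sigma\tau)^{-1/2})$ by Lemma \ref{momenta}(ii), and that of $\gamma\mathcal H$ is $O(\gamma)$. All three tend to $0$ by (\ref{scales}).

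\step{2} The rest of (\ref{fd}) gives finitely many terms $N^{1-d}\int\chi\sum c_zh_z\,dt$. Here $h=p_xp_y-1_{x=y}$ and $c_z=b_zg_z$, with $g$ rotation invariant and odd. By truncation, $h$ is the sum of a bounded continuous function of mean zero and of a remainder. The remainder has an arbitrarily small $L^4$ norm and a fixed growth bound. By Lemma \ref{momenta}(i), we may therefore assume that $h$ is bounded.

Let $\bar c_z$ be the average of $c_{z+y}$ over $y\in\Lambda_{k(\ell+1)}$. Then $\sum(c_z-\bar c_z)h_z$ is an average of the sums $\sum c_z(h_z-h_{z-y})$. We pass from $h_z$ to $h_{z-y}$ by a bounded number of exchanges along edges near $z$, and these do not affect $c_z$. Telescoping, we write $\sum(c_z-\bar c_z)h_z=\sum_eB_e$, with $B_e^e=-B_e$ and $|B_e|\leq C_k$. By Lemma \ref{momenta}(ii), this part contributes $O((\sigma\tau)^{-1/2})$ for fixed $k$.

By Lemma \ref{momenta}(i), the contribution of $\sum\bar c_zh_z$ is at most
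$$C\Big(N^{-d}\sum_z\int\bar c_z^{\,2}\,d\bar\nu_N\Big)^{1/2}+o(1).$$
Except for $O(N^{d-1})$ values of $z$, the coefficient $b$ is constant up to $O(1/N)$ on the points of $(\ell+1)\Z^d$ in the averaging box. By Lemma \ref{profiles}(i) with $j=\ell+1$, this contribution vanishes when $N\to\infty$ and then $k\to\infty$.
\end{proof}

The second estimate will allow us to pass to the limit in the exact equation $\partial_tS^N=iP^NS^N$.

\begin{prop}\label{josephson}
For every smooth function $f$ on $[0,T]\times\T^d$,
$$\lim_{R\to\infty}\limsup_N\ \E\big|\la P^N,f\,(S^N-\Pi_RS^N)\ra\big|=0 .$$
\end{prop}

\begin{proof}
By Lemma \ref{momenta}(iii) and Lemma \ref{profiles}(ii), the contribution of $S^{N,k}-\Pi_RS^N$ is small when $k$ and $R$ are large. Let $f_x$ be the cell averages of $f$. A summation by parts shows that $\la P^N,f(S^N-S^{N,k})\ra$ is the average over $y\in\Lambda_k$ of
$$\tau N^{-d}\int_0^T\sum_xe^{i\theta_x}\big(f_xp_x-f_{x-y}\,p_{x-y}\big)dt .$$
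Replacing $f_{x-y}$ by $f_x$ costs $O(k/N)$, by Lemma \ref{momenta}(iii). We then write $p_x-p_{x-y}$ as a sum of terms $\pm\nabla_ep$ along a path. By Lemma \ref{momenta}(ii), what remains is at most $C_k\tau N^{-1}(\sigma\tau)^{-1/2}$ in mean. This tends to $0$ by (\ref{scales}).
\end{proof}

\subsection{Proof of Theorem \ref{hydro}}

Since $T$ is arbitrary, it is enough to identify the limits of $S^N_T$ and of $P^N$ on $[0,T]$.

\step{1} We extract a limit. For a smooth $\varphi$, Lemma \ref{momenta}(iii) with $c=1_{[s,t]}\varphi S^N$ gives
$$\E\Big|\int(S^N_t-S^N_s)\varphi\Big|\leq C|t-s|^{1/2}.$$
The Fourier coefficients of $S^N$ are therefore bounded in mean in $W^{1/4,1}(0,T)$. As they are also bounded by $1$, they are tight in $L^2(0,T)$, and $S^N$ is tight in $L^2(0,T;H^{-1})$. Let $(e_i)$ be a smooth orthonormal basis of $L^2([0,T]\times\T^d;\R)$. Along a subsequence,
$$\big(S^N,\ S^N_T,\ (\la P^N,e_i\ra)_i\big)\longrightarrow\big(S,\ S^*,\ (P_i)_i\big)\qquad\text{in law}.$$
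We apply Lemma \ref{momenta}(iii) to larger and larger finite families of linear combinations of the $e_i$, with $\delta=1$. This gives $\E\sum P_i^2<\infty$, so $P=\sum P_ie_i$ belongs to $L^2$. By Lemma \ref{profiles}(iii) for $\bar\nu_N$, almost surely $S_t\in\cM$ for almost every $t$, and $\int_0^T\|\nabla S_t\|^2dt<\infty$.

\step{2} We pass to the limit in the equation for the spins. For fixed $f$ and $R$, the functions $c^N=f\,\Pi_RS^N$ converge in law in $L^2$ to $c=f\,\Pi_RS$. Given $\delta>0$, choose finitely many linear combinations $g^1,\dots,g^n$ of the $e_i$ such that, with probability at least $1-\delta$, $c^N$ is within $\delta$ of one of them. By Lemma \ref{momenta}(iii), simultaneously for all $i$ with $\|c^N-g^i\|\leq2\delta$,
$$|\la P^N,c^N\ra-\la P^N,g^i\ra|\leq\delta(M+C),$$
where $\limsup\E M$ is bounded independently of $\delta$ and $n$. Let $(\omega_i)$ be a continuous partition of unity on the union of the closed balls $B(g^i,\delta)$, subordinate to the balls $B(g^i,2\delta)$. Then $\la P^N,c^N\ra$ is close in probability to $\sum\omega_i(c^N)\la P^N,g^i\ra$. The latter converges in law to $\sum\omega_i(c)\la P,g^i\ra$, which is close in probability to $\la P,c\ra$. Hence $\la P^N,c^N\ra\to\la P,c\ra$, jointly with the variables of Step 1. In the same way $\la P^N,f\ra\to\la P,f\ra$.

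With Proposition \ref{josephson} we conclude that almost surely, for all smooth $f$,
$$\int S^*f(T)-\int S_0f(0)=\la S,\partial_tf\ra+i\la P,fS\ra .$$
For almost every point of $\T^d$, this is a linear differential equation in time. Its solution is
\begin{equation}\label{phase}
S_t=S_0e^{i\Theta_t},\qquad S^*=S_0e^{i\Theta_T},\qquad\text{where }\Theta_t=\int_0^tP_s\,ds .
\end{equation}
The function $S_t/S_0$, extended by $1$ for $t<0$, is an $H^1$ map from $(-1,T)\times\T^d$ to the circle. On the product of $(-1,T)$ with a cube, it has an $H^1$ lifting that vanishes for $t<0$ [BZ]. The time derivative of this lifting is $P$, so the lifting is $\Theta$. Therefore $\Theta\in H^1$, and
\begin{equation}\label{gradient}
D(S_t)=D(S_0)+\nabla\Theta_t\qquad\text{for almost every }t .
\end{equation}

\step{3} We pass to the limit in the balance of angular momentum. Let $a_N=N/\tau$, so that $\gamma N^2/\tau=1-a_N$. Let $X_t=\tau N^{-d}\sum\varphi_xp_x$. Then
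$$a_N^2\,dX_t+(1-a_N)X_t\,dt=-J_N(\varphi)\,dt+\sigma N^{2-d}\sum_x(\Delta\varphi)_xp_x\,dt+d\mathcal R_t ,$$
where $\Delta$ is the lattice Laplacian and $\mathcal R$ is a martingale. The variance of $\mathcal R_T$ is at most $CN^{4-2d}\tau^{-1}(N^{d-2}+\gamma N^d)\leq CN^{2-d}$. The term with $\Delta\varphi$ is $O(1/N)$ in mean, by Lemma \ref{momenta}(i). We have $a_N^2X_0\to a\int v_0\varphi$ in probability. This is an assumption when $a>0$, and follows from Lemma \ref{momenta}(i) when $a=0$, in which case we set $v_0=0$.

We integrate against a smooth function $\chi(t)$ with $\chi(T)=0$. By Lemma \ref{momenta}(iii), $X_t$ can be replaced by $\int P^N_t\varphi$ in the time integrals. By Proposition \ref{BG}, $J_N$ can be replaced by $J_{N,\ell}$. We then apply Theorem \ref{current} to $\bar\nu_N$, and let $N\to\infty$ and $\ell,R\to\infty$. With (\ref{gradient}), we obtain almost surely
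$$-a^2\la P,\chi'\varphi\ra-a\chi(0)\int v_0\varphi+(1-a)\la P,\chi\varphi\ra=-\Upsilon\int_0^T\chi(t)\int\big(D(S_0)+\nabla\Theta_t\big)\cdot\nabla\varphi\;dt .$$

This is the weak form of (\ref{pde}) for $\vartheta=\vartheta_0+\Theta$. If $-\Delta\varphi=\omega^2\varphi$ on $\T^d$, the function $z(t)=\int\Theta_t\varphi$ solves
$$a^2z''+(1-a)z'+\Upsilon\omega^2z=-\Upsilon\int D(S_0)\cdot\nabla\varphi,\qquad z(0)=0,$$
with $az'(0)=\int v_0\varphi$ if $a>0$. This problem has a unique solution. Hence $\Theta=\vartheta-\vartheta_0$ is deterministic, and by (\ref{phase}) $S^*=me^{i\vartheta(T)}$ and $P=\partial_t\vartheta$. All subsequential limits are equal and deterministic, so the convergence holds in probability along the whole sequence. \qed

\section*{Bibliography}
{\small
\begin{itemize}
\item[] [AG] Aizenman, M. and Grimmett, G., Strict monotonicity for critical points in percolation and ferromagnetic models. \textit{J. Stat. Phys.} \textbf{63} (1991), 817--835.

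\item[] [BEO] Braxmeier-Even, N. and Olla, S., Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise. \textit{Arch. Ration. Mech. Anal.} \textbf{213} (2014), 561--585.

\item[] [BO] Balaban, T. and O'Carroll, M., Low temperature properties for correlation functions in classical $N$-vector spin models. \textit{Commun. Math. Phys.} \textbf{199} (1999), 493--520.

\item[] [BZ] Bethuel, F. and Zheng, X., Density of smooth functions between two manifolds in Sobolev spaces. \textit{J. Funct. Anal.} \textbf{80} (1988), 60--75.

\item[] [D] Dunlop, F., Correlation inequalities for multicomponent rotators. \textit{Commun. Math. Phys.} \textbf{49} (1976), 247--256.

\item[] [DW] Dario, P. and Wu, W., Massless phases for the Villain model in $d\geq3$. \textit{Ast\'erisque} \textbf{447} (2024); and Parallel spin wave for the Villain model, arXiv:2507.04098.

\item[] [FBJ] Fisher, M. E., Barber, M. N. and Jasnow, D., Helicity modulus, superfluidity, and scaling in isotropic systems. \textit{Phys. Rev. A} \textbf{8} (1973), 1111--1124.

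\item[] [FFL] Fritz, J., Funaki, T. and Lebowitz, J. L., Stationary states of random Hamiltonian systems. \textit{Probab. Theory Related Fields} \textbf{99} (1994), 211--236.

\item[] [FP] Fr\"ohlich, J. and Pfister, C.-E., Spin waves, vortices, and the structure of equilibrium states in the classical XY model. \textit{Commun. Math. Phys.} \textbf{89} (1983), 303--327.

\item[] [FS] Funaki, T. and Spohn, H., Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \textit{Commun. Math. Phys.} \textbf{185} (1997), 1--36.

\item[] [FSS] Fr\"ohlich, J., Simon, B. and Spencer, T., Infrared bounds, phase transitions and continuous symmetry breaking. \textit{Commun. Math. Phys.} \textbf{50} (1976), 79--95.

\item[] [Ge] Georgii, H.-O., \textit{Gibbs Measures and Phase Transitions}. Second edition, de Gruyter, 2011.

\item[] [Gi] Ginibre, J., General formulation of Griffiths' inequalities. \textit{Commun. Math. Phys.} \textbf{16} (1970), 310--328.

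\item[] [GKMMN] Gao, Y., Kirkpatrick, K., Marzuola, J., Mattingly, J. and Newhall, K., Limiting behaviors of high dimensional stochastic spin ensembles. arXiv:1806.05282.

\item[] [GOVW] Grunewald, N., Otto, F., Villani, C. and Westdickenberg, M. G., A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{45} (2009), 302--351.

\item[] [GPV] Guo, M. Z., Papanicolaou, G. C. and Varadhan, S. R. S., Nonlinear diffusion limit for a system with nearest neighbor interactions. \textit{Commun. Math. Phys.} \textbf{118} (1988), 31--59.

\item[] [HH] Halperin, B. I. and Hohenberg, P. C., Hydrodynamic theory of spin waves. \textit{Phys. Rev.} \textbf{188} (1969), 898--918.

\item[] [KL] Kipnis, C. and Landim, C., \textit{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\item[] [KPV] Kunz, H., Pfister, C.-E. and Vuillermot, P.-A., Inequalities for some classical spin vector models. \textit{J. Phys. A} \textbf{9} (1976), 1673--1683.

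\item[] [LP] Lebowitz, J. L. and Pfister, C.-E., Surface tension and phase coexistence. \textit{Phys. Rev. Lett.} \textbf{46} (1981), 1031--1033.

\item[] [LS] Lieb, E. H. and Sokal, A. D., A general Lee--Yang theorem for one-component and multicomponent ferromagnets. \textit{Commun. Math. Phys.} \textbf{80} (1981), 153--179.

\item[] [MMP] Messager, A., Miracle-Sol\'e, S. and Pfister, C.-E., Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \textit{Commun. Math. Phys.} \textbf{58} (1978), 19--29.

\item[] [OVY] Olla, S., Varadhan, S. R. S. and Yau, H.-T., Hydrodynamical limit for a Hamiltonian system with weak noise. \textit{Commun. Math. Phys.} \textbf{155} (1993), 523--560.

\item[] [PL] Penrose, O. and Lebowitz, J. L., On the exponential decay of correlation functions. \textit{Commun. Math. Phys.} \textbf{39} (1974), 165--184.

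\item[] [RS] Regev, O. and Stephens-Davidowitz, N., An inequality for Gaussians on lattices. \textit{SIAM J. Discrete Math.} \textbf{31} (2017), 749--757.

\item[] [S] Spohn, H., Fluctuating hydrodynamics for a chain of nonlinearly coupled rotators. arXiv:1411.3907.

\item[] [Y] Yau, H.-T., Relative entropy and hydrodynamics of Ginzburg--Landau models. \textit{Lett. Math. Phys.} \textbf{22} (1991), 63--80.
\end{itemize}
}

\end{document}
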